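\documentclass[12pt]{amsart}
\usepackage{amssymb,mathtools,mathrsfs}
\usepackage[hidelinks]{hyperref}

\newcommand\N{\mathbb{N}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\R{\mathbb{R}}
\newcommand\RR{\mathscr{R}}
\newcommand\CC{\mathscr{C}}
\newcommand\BB{\mathfrak{B}}
\DeclareMathOperator\Homeo{Homeo}
\DeclareMathOperator\Diff{Diff}
\DeclareMathOperator\Symp{Symp}
\DeclareMathOperator\Cont{Cont}
\DeclareMathOperator\SL{SL}
\DeclareMathOperator\GL{GL}
\DeclareMathOperator\Sp{Sp}
\DeclareMathOperator\ro{RO}
\DeclareMathOperator\cl{cl}
\DeclareMathOperator\Int{int}
\DeclareMathOperator\supp{supp}
\DeclareMathOperator\Run{Run}
\DeclareMathOperator\Stop{Stop}
\DeclareMathOperator\Pow{Pow}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}
\title{First-order rigidity of Polish groups of homeomorphisms}
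\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a Polish group acting faithfully and topologically transitively on a
separable metrizable space, and suppose that every nonempty open set supports
uncountably many elements of $G$. We prove that $G$ is bi-interpretable with
second-order arithmetic. Moreover, every property of such groups that can be stated
in second-order arithmetic is expressed by one group sentence, and this sentence
remains correct in all uncountable Polish groups. It follows that the homeomorphism
group of a compact connected manifold is the only uncountable Polish group
satisfying a certain sentence. The same holds for the diffeomorphism,
volume-preserving and contactomorphism groups of closed connected manifolds, and
for symplectomorphism groups of rational forms. We also obtain a first-order form
of Rubin's theorem in which the second group is not assumed to act on anything.
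Finally, we show that it is independent of ZFC whether every closed symplectic
manifold is determined, up to scale, by the first-order theory of its
symplectomorphism group.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

Let $X$ be a nonempty regular Hausdorff space, and let $G$ be a group acting
faithfully on $X$ by homeomorphisms. For an open set $U$, we denote by $G[U]$ the
subgroup of elements that are the identity outside $U$. The action is \emph{locally
moving} if $G[U]\neq1$ whenever $U$ is nonempty, and \emph{locally uncountable} if
all of these subgroups are uncountable. It is \emph{topologically transitive} if
any two nonempty open sets have translates that meet. A \emph{$\pi$-base} is a
family of nonempty open sets such that every nonempty open set contains one of them.

We write $\RR$ for the class of Polish groups that admit a faithful, locally
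uncountable, topologically transitive action on a regular Hausdorff space with a
countable $\pi$-base. The action is not required to be continuous in the group
variable. The class $\RR$ contains the groups of homeomorphisms, diffeomorphisms,
symplectomorphisms and contactomorphisms of connected manifolds. It also contains
totally disconnected groups, such as Neretin's groups and profinite branch groups.
Throughout, manifolds are second countable and of positive dimension, and
first-order statements about groups are in the language of abstract groups.

Rubin showed that a sufficiently rich group of homeomorphisms determines the space
on which it acts, and asked how much of this is visible to first-order logic
\cite{Rubin1989,Rubin1996}. Kim, Koberda and de la Nuez Gonz\'alez proved that one
sentence distinguishes $\Homeo(M)$ from the homeomorphism groups of all other
compact manifolds \cite{KKN}. They later treated diffeomorphism groups, including
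volume-preserving ones \cite{KKNdiff}. Koberda and de la Nuez Gonz\'alez proved
that a closed combinatorial manifold is determined by the theory of any locally
approximating group acting on it, among locally approximating actions \cite{KN}.
In each of these theorems, the group being compared is assumed to act on a manifold
already, in a prescribed way.

The aim of this paper is to remove that assumption. We compare a group in $\RR$
with an arbitrary uncountable Polish group, and we determine exactly what its
first-order theory says about it. The proof makes no use of the local structure of
$X$, and so it applies to all the classical geometries at once.

\subsection{Second-order arithmetic and definable classes}
By \emph{second-order arithmetic} we mean the standard structure
$(\N,\mathcal P(\N),+,\times,\in)$. Subsets of $\N$ are called reals.

\begin{thm}\label{thm:biint}
Every group in $\RR$ is bi-interpretable, with parameters, with second-order
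arithmetic.
\end{thm}

For homeomorphism groups of manifolds, interpretations of second-order arithmetic
were constructed in \cite{KKN,KNsecond}.

A Polish group is the completion of a countable dense subgroup in a compatible
complete metric, and so it is described by a real $c$. We call $c$ a \emph{code},
and write $G_c$ for the group it describes. A class $\CC$ of Polish groups is
\emph{definable} if there is a parameter-free formula $\psi$ of second-order
arithmetic such that $\CC$ consists of the groups topologically isomorphic to $G_c$
for some code $c$ satisfying $\psi$. The Polish models of a group sentence always
form a definable class. Our main result is a converse.

\begin{thm}\label{thm:main}
For every definable class $\CC$ there is a group sentence $\Theta_\CC$ such that,
for every uncountable Polish group $H$,
\[
 H\models\Theta_\CC\quad\Longleftrightarrow\quad H\in\RR\cap\CC .
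\]
\end{thm}

In particular, membership in $\RR$ is itself expressed by one sentence. The
restriction to uncountable groups is necessary, since a countable elementary
subgroup is Polish in the discrete topology.

\subsection{Finite axiomatizability}
We say that a Polish group $G$ is \emph{finitely axiomatizable among Polish groups}
if it satisfies a sentence all of whose uncountable Polish models are topologically
isomorphic to $G$. This is the analogue of quasi-finite axiomatizability for
finitely generated groups \cite{Nies}, which is known for Thompson's groups $F$ and
$T$ \cite{Lasserre} and for certain locally approximating groups \cite{KN}. The
corresponding notion for profinite groups is studied in \cite{NST}.

\begin{thm}\label{thm:fa}
Each of the following groups is finitely axiomatizable among Polish groups.
\begin{enumerate}
\item $\Homeo(M)$, for a compact connected manifold $M$.
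\item $\Diff^r(M)$, for a closed connected smooth manifold $M$ and
$r\in\{1,2,\ldots,\infty\}$, and the group of smooth diffeomorphisms preserving a
volume form when $\dim M\geq2$.
\item $\Cont(M,\xi)$, for a closed connected contact manifold.
\item $\Symp(M,\omega)$, for a closed connected symplectic manifold such that a
nonzero multiple of $[\omega]$ is rational.
\item The homeomorphism groups of the Cantor set and the Hilbert cube, Neretin's
groups, and the closure of the first Grigorchuk group in the automorphism group of
the binary tree.
\end{enumerate}
\end{thm}

To our knowledge, none of these groups was previously known to be determined among
uncountable Polish groups even by its complete theory.

\subsection{Action rigidity}
An action is \emph{locally dense} if, whenever $x$ lies in an open set $U$, the
closure of the $G[U]$-orbit of $x$ is a neighborhood of $x$. By Rubin's theorem, a
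group has at most one faithful locally dense action on a locally compact Hausdorff
space without isolated points, up to equivariant homeomorphism
\cite{Rubin1989,BEM}. For Polish groups, one sentence can force such an action to
exist.

\begin{thm}\label{thm:action}
For every closed connected topological manifold $M$ there is a group sentence
$\Theta_M$ such that an uncountable Polish group satisfies $\Theta_M$ if and only
if it admits a faithful, locally dense, locally uncountable action on $M$.
\end{thm}

No triangulation of $M$ is required, and the action may preserve a volume,
symplectic or contact structure. On the other hand, our results do not apply to
countable groups, which are the main concern of \cite{KN}, or to non-Polish groups
such as the H\"older diffeomorphism groups included in \cite{KKNdiff}.

\subsection{Contact and symplectic manifolds}
Contact manifolds, and symplectic manifolds up to scale, are determined by the
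abstract isomorphism types of their automorphism groups; see \cite{Banyaga}. We
obtain the following first-order version.

\begin{thm}\label{thm:geometry}
Let $M$ and $N$ be connected smooth manifolds, with $M$ closed.
\begin{enumerate}
\item If $\xi,\eta$ are contact structures on $M,N$ and
$\Cont(M,\xi)\equiv\Cont(N,\eta)$, then $(M,\xi)$ and $(N,\eta)$ are
contactomorphic.
\item Let $\omega,\eta$ be symplectic forms on $M,N$ with
$\Symp(M,\omega)\equiv\Symp(N,\eta)$. Then every $C^\infty$ neighborhood of
$\omega$ contains a form $\lambda\varphi^*\eta$, with $\lambda\in\R\setminus\{0\}$
and $\varphi\colon M\to N$ a diffeomorphism. If a nonzero multiple of $[\omega]$ is
rational, one can arrange that $\lambda\varphi^*\eta=\omega$.
\end{enumerate}
\end{thm}

Whether the rationality hypothesis can be dropped depends on set theory.

\begin{thm}\label{thm:independence}
\leavevmode
\begin{enumerate}
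\item Assume $V=L$. If $G\in\RR$ and $H\equiv G$ is an uncountable Polish group,
then $H\cong G$. In particular, connected symplectic manifolds with elementarily
equivalent symplectomorphism groups are symplectomorphic up to scale.
\item Assume that all projective sets have the Baire property. Then there are
linear symplectic forms $\omega,\eta$ on the torus $T^4$ which are not
symplectomorphic up to scale, and such that
$\Symp(T^4,\omega)\equiv\Symp(T^4,\eta)$.
\end{enumerate}
\end{thm}

Both hypotheses are consistent relative to ZFC, the second by a theorem of Shelah
\cite{Shelah}. This dichotomy, and the way the two hypotheses are used, follow
Hanson, Koberda, de la Nuez Gonz\'alez and Rosendal \cite{HKNR}, who found it for
homeomorphism groups of noncompact manifolds. Here it occurs on a single closed
four-manifold.

\subsection{Organization of the paper}
Section~\ref{sec:ro} relates the Polish topology to the algebra of regular open
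sets. Section~\ref{sec:arith} interprets second-order arithmetic and defines an
enumeration of a $\pi$-base from four parameters. Section~\ref{sec:fa} proves
Theorems~\ref{thm:biint} and~\ref{thm:main}, and Section~\ref{sec:geometry} deduces
the remaining results.

\section{Regular open sets and generic elements}\label{sec:ro}

\subsection{Expressibility}
The regular open subsets of $X$ form a complete Boolean algebra $\ro(X)$. Finite
meets are intersections, the complement is $U^\perp=X\setminus\cl U$, and joins are
given by $\bigoplus_iU_i=\Int\cl\bigcup_iU_i$. We write $U-V=U\cap V^\perp$. Since
$X$ is regular, $\ro(X)$ is a base for the topology. The \emph{extended support} of
$g$ is $\supp^e(g)=\Int\cl\{x:gx\neq x\}$. We use the following theorem of Rubin
\cite{Rubin1996}; a short proof is given in \cite[Section~2]{BEM}.

\begin{thm}[Rubin]\label{thm:rubin}
There is a parameter-free formula $h\preceq g$ which, in every locally moving group
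of homeomorphisms of a Hausdorff space, holds exactly when
$\supp^e(h)\subseteq\supp^e(g)$.
\end{thm}

Thus the poset of extended supports is uniformly interpretable, and the group acts
on it by conjugation.

\subsection{Closed sets}
In this subsection $G$ is a Polish group with a faithful locally moving action on
$X$. We use repeatedly that if $gW\cap W=\varnothing$, then $g$ commutes with no
nontrivial element of $G[W]$.

\begin{lem}\label{lem:closed}
For $U,V\in\ro(X)$, the sets $G[U]$ and $\{g:gU\subseteq V\}$ are closed in $G$.
\end{lem}
\begin{proof}
The subgroups $G[U]$ and $G[U^\perp]$ commute. If $g\notin G[U]$, then $g$ moves a
point of $X\setminus U=\cl(U^\perp)$. It therefore moves some nonempty open
$W\subseteq U^\perp$ off itself, and does not centralize $G[W]$. Hence $G[U]$ is
the centralizer of $G[U^\perp]$, and is closed.

If $gU\not\subseteq V$, then $gU-V$ is nonempty and supports a nontrivial element.
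Thus $gU\subseteq V$ if and only if $ghg^{-1}\in G[V]$ for all $h\in G[U]$. This is
a closed condition on $g$.
\end{proof}

\begin{lem}\label{lem:ccc}
Every family of pairwise disjoint nonempty open subsets of $X$ is countable.
\end{lem}
\begin{proof}
For each $U$ in the family, choose noncommuting elements $a_U,b_U\in G[U]$. The
open set $\{g:[g,b_U]\neq1\}$ contains $a_U$, but contains no $a_V$ with $V\neq U$.
The elements $a_U$ are thus distinct and form a discrete subset of a separable
metrizable space.
\end{proof}

Suppose now that $(B_i)_{i\in\N}$ is a $\pi$-base of regular open sets, and put
\begin{equation}\label{eq:diagram}
 D(g)=\{(i,j):gB_i\subseteq B_j\}.
\end{equation}
The next lemma is in the spirit of Kallman's uniqueness theorems for Polish
topologies \cite{Kallman}.

\begin{lem}\label{lem:continuity}
The map $D$ is injective. If $H$ is Polish and $\varphi\colon H\to G$ is an
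injective homomorphism with locally moving image, then $\varphi$ is continuous.
\end{lem}
\begin{proof}
If $g\neq h$, choose a nonempty open $W$ with $gW\cap hW=\varnothing$. Choose
$B_j\subseteq gW$ and then $B_i\subseteq g^{-1}B_j$. The pair $(i,j)$ lies in
$D(g)$ but not in $D(h)$.

The closed sets $\{g:gB_i\subseteq B_j\}$ therefore separate the points of $G$, and
so they generate its Borel $\sigma$-algebra \cite[Section~14]{Kechris}. Their
preimages under $\varphi$ are closed, by Lemma~\ref{lem:closed} applied to $H$.
Hence $\varphi$ is Borel, and a Borel homomorphism of Polish groups is continuous
\cite[Theorem~9.10]{Kechris}.
\end{proof}

In particular, an abstract isomorphism between a group in $\RR$ and any Polish
group is a homeomorphism.

\subsection{Aperiodic elements}
From here to the end of Section~\ref{sec:arith}, we fix $G\in\RR$ and an action on
$X$ as in the definition of $\RR$. For nonempty $U\in\ro(X)$, the group $G[U]$ is
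closed and uncountable. It is therefore a Polish group that is not discrete.

We say that $g$ is \emph{aperiodic on $U$} if no positive power of $g$ is the
identity on a nonempty open subset of $U$. When $U=X$ we just say aperiodic. If $g$
is aperiodic on $U$, then for each $n$ every nonempty open subset of $U$ contains a
nonempty $O\in\ro(X)$ such that $O,gO,\ldots,g^nO$ are pairwise disjoint.

\begin{lem}\label{lem:generic}
For nonempty $U\in\ro(X)$, the elements that are aperiodic on $U$ form a comeager
subset of $G[U]$. Consequently, every regular open set is an extended support.
\end{lem}
\begin{proof}
We adapt the proof in \cite{BEM} that rigid stabilizers have infinite exponent. Let
$k\geq1$, and let $V\subseteq U$ be a nonempty regular open set. The set
\[
 \{g\in G[U]:g^k|_V=\mathrm{id}\}=\{g\in G[U]:g^k\in G[V^\perp]\}
\]
is closed. Suppose that it contains a nonempty open subset $\mathcal O$ of $G[U]$.
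Choose $g\in\mathcal O$ and $x\in V$ so that the period $d\leq k$ of $x$ under $g$
is as large as possible. Choose a regular open neighborhood $W\subseteq V$ of $x$
with $W,gW,\ldots,g^{d-1}W$ pairwise disjoint. By maximality, $g^d$ is the identity
on $W$.

Since $G[W]$ is not discrete, there is a nontrivial $h\in G[W]$ with
$gh\in\mathcal O$. Let $y\in W$ be moved by $h$. For $1\leq i\leq d$ we have
$(gh)^iy=g^ihy$. This point lies outside $W$ when $i<d$, and equals $hy\neq y$ when
$i=d$. The period of $y$ under $gh$ thus exceeds $d$, a contradiction.

Letting $k$ vary, and letting $V$ run through a countable $\pi$-base, gives the
first assertion. An element of $G[U]$ that is aperiodic on $U$ has extended support
$U$.
\end{proof}

By Theorem~\ref{thm:rubin}, we may now quantify over all of $\ro(X)$, uniformly in
$G\in\RR$. The Boolean operations, the join of a definable family, and the relation
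``$g$ agrees with $h$ on $U$'' are all first-order expressible.

\begin{lem}\label{lem:product}
Let $M_0,M_1,\ldots$ be pairwise disjoint nonempty regular open sets. There is an
element $b\in G$ that preserves each $M_j$ and is aperiodic on each $M_j$.
\end{lem}
\begin{proof}
Fix a complete compatible metric on $G$. By Lemma~\ref{lem:generic} we may choose
successively $b_j\in G[M_j]$, aperiodic on $M_j$, so close to the identity that
$b_0\cdots b_j$ is within $2^{-j}$ of $b_0\cdots b_{j-1}$. Let $b$ be the limit of
these products. For $k\geq j$, the element $b_j^{-1}(b_0\cdots b_k)$ lies in the
closed subgroup $G[M_j^\perp]$. Hence $b$ agrees with $b_j$ on $M_j$.
\end{proof}

\section{Interpreting second-order arithmetic}\label{sec:arith}

In \cite{KN}, numbers are represented by finite strings of connected components,
and are compared by moving one string onto another. Neither components nor such
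moves are available in our setting. Instead, we compare two orbit segments by
running the same small counter along each of them. In this section, capital letters
other than $G$, $X$ and $D$ denote regular open sets, and all formulae are
independent of $G$.

\subsection{Clocks}
Given $c\in G$ and sets $L,E$, put
\[
 L^{(n)}=L\cap\bigcap_{k<n}c^{-k}(E^\perp),\qquad L_n=L^{(n)}\cap c^{-n}(E).
\]
We call these the \emph{running sets} and the \emph{arrival sets} of the triple
$(c,L,E)$. Thus $L_n$ is the part of $L$ whose first visit to $E$ occurs at time
$n$, and $L_n=L^{(n)}-L^{(n+1)}$. Put
\[
 \Run(c,L,E)=\bigoplus_nc^nL^{(n)},\qquad
 \Stop(c,L,E)=\Run(c,L,E)\cap E=\bigoplus_nc^nL_n .
\]
The set $\Run(c,L,E)$ is the least $Z\in\ro(X)$ satisfying $L\subseteq Z$ and
$c(Z-E)\subseteq Z$. Hence $\Run$ and $\Stop$ are definable.

\begin{defn}\label{def:clock}
A \emph{clock} is a tuple $\kappa=(c,O,L,E)$ with $cO=O$ and $L,E\subseteq O$. An
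\emph{extension of $\kappa$ along $g\in G$} is a triple $(d,F,S)$, with $d\in G$,
such that:
\begin{enumerate}
\item[(E1)] $d$ agrees with $c$ on $O$, and $F\cap O=E$;
\item[(E2)] $dS=S$, the elements $dg$ and $gd$ agree on $S$, and
$g(S\cap F)=gS\cap F$;
\item[(E3)] $\Run(gd,L,F)-F\subseteq S$.
\end{enumerate}
\end{defn}

These are first-order conditions. The element $gd$ takes one step along $g$ and
advances the clock by one step. The following lemma says that this description is
correct for every extension.

\begin{lem}\label{lem:sound}
Let $(d,F,S)$ be an extension of $\kappa$ along $g$. The triples $(c,L,E)$ and
$(gd,L,F)$ have the same running sets, and
\[
 (gd)^n=g^nc^n=d^ng^n\quad\text{on }L^{(n)}.
\]
In particular, $\Stop(gd,L,F)=\bigoplus_ng^nc^nL_n$.
\end{lem}
\begin{proof}
Let $L^{(n)}$ denote the running sets of $(c,L,E)$. We prove the following
statements by induction on $n$.
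\begin{enumerate}
\item[(i)] The $n$th running set of $(gd,L,F)$ is $L^{(n)}$, and $(gd)^n=g^nc^n$ on
this set.
\item[(ii)] For all $j\in\Z$, we have $dg^nc^j=g^nc^{j+1}$ on $L^{(n)}$.
\item[(iii)] For all $j\in\Z$, we have
$g^nc^jL^{(n)}\cap F=g^n(c^jL^{(n)}\cap E)$.
\end{enumerate}
Note that (ii) implies $d^jg^n=g^nc^j$ on $L^{(n)}$ for all $j\in\Z$.

For $n=0$, the statements follow from (E1), since $c^jL\subseteq O$. Assume them
for $n$. By (i), and by (iii) with $j=n$, the next running set of $(gd,L,F)$ is
$L^{(n+1)}$. It follows that
\[
 g^nc^nL^{(n+1)}\subseteq\Run(gd,L,F)-F\subseteq S .
\]
Since $S$ is $d$-invariant, (ii) gives $g^nc^jL^{(n+1)}\subseteq S$ for every
$j\in\Z$. On $L^{(n+1)}$ we therefore have
\[
 dg^{n+1}c^j=gdg^nc^j=g^{n+1}c^{j+1},
\]
which is (ii) for $n+1$. For $W\subseteq S$, condition (E2) gives
$gW\cap F=g(W\cap F)$. Taking $W=g^nc^jL^{(n+1)}$ proves (iii) for $n+1$. Finally,
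$(gd)^{n+1}=gdg^nc^n=g^{n+1}c^{n+1}$ on $L^{(n+1)}$, which completes (i).
\end{proof}

A \emph{standard clock of length $n$ in $O$} is a clock $(c,O,L,E)$ such that
$c\in G[O]$, the sets $L,cL,\ldots,c^nL$ are nonempty and pairwise disjoint, and
$E=c^nL$. By Lemma~\ref{lem:generic}, such clocks exist for every $n$ in every
nonempty $O$.

\begin{lem}\label{lem:complete}
Let $\kappa$ be a standard clock of length $n$ in $O$, and suppose that
$O,gO,\ldots,g^nO$ are pairwise disjoint. Then
\[
 d=\prod_{i=0}^ng^icg^{-i},\qquad F=\bigoplus_{i=0}^ng^iE,\qquad
 S=\bigoplus_{i=0}^{n-1}g^iO
\]
is an extension of $\kappa$ along $g$, and
\[
 \Run(gd,L,F)=\bigoplus_{i=0}^ng^ic^iL,\qquad \Stop(gd,L,F)=g^nE .
\]
\end{lem}
\begin{proof}
For $i\leq n$, the element $d$ preserves $g^iO$ and agrees there with
$g^icg^{-i}$. This gives (E1) and $dS=S$. It also gives $dg=gd$ on $g^iO$ for
$i<n$, and hence on $S$ by continuity. Both $g(S\cap F)$ and $gS\cap F$ equal
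$\bigoplus_{i=1}^ng^iE$. Finally, $(gd)^iL=g^ic^iL$ for $i\leq n$. This set lies in
$S-F$ when $i<n$, and in $F$ when $i=n$.
\end{proof}

\subsection{Rulers and numbers}
A \emph{ruler} is a triple $\tau=(b,A,T)$ whose arrival sets $N_0,N_1,\ldots$ are
all nonempty and have join $A$. For $\gamma\in G$, the triple
$\gamma\tau=(\gamma b\gamma^{-1},\gamma A,\gamma T)$ is a ruler with arrival sets
$\gamma N_n$. Being a ruler is not asserted to be first-order; a ruler will be a
parameter.

We say that a clock $\kappa=(c,O,L,E)$ \emph{measures} $\tau$ if $L\subseteq A$ and
$\kappa$ has an extension $(d,F,S)$ along $b$ such that
\begin{equation}\label{eq:measures}
 dT=T,\qquad \Run(bd,L,F)\cap T=\Stop(bd,L,F).
\end{equation}

\begin{lem}\label{lem:measure}
Let $\tau$ be a ruler.
\begin{enumerate}
\item If $\kappa$ measures $\tau$, then the arrival sets of $(c,L,E)$ satisfy
$L_n\subseteq N_n$ for all $n$.
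\item If $O\subseteq N_n$, then every standard clock of length $n$ in $O$ measures
$\tau$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) By Lemma~\ref{lem:sound}, for $k\leq n$ the set $(bd)^kL_n=d^kb^kL_n$ lies in
$\Run(bd,L,F)$. It is disjoint from $F$ for $k<n$, and contained in $F$ for $k=n$.
By \eqref{eq:measures}, the same holds with $T$ in place of $F$. Since $dT=T$, the
set $b^kL_n$ is disjoint from $T$ for $k<n$ and contained in $T$ for $k=n$. Thus
$L_n\subseteq N_n$.

(2) The sets $b^iO$ with $i<n$ are disjoint from $T$, while $b^nO\subseteq T$. They
are pairwise disjoint: if $b^iO$ met $b^jO$ with $i<j\leq n$, then $b^{n-j+i}O$
would meet $T$. Take the extension given by Lemma~\ref{lem:complete}. The element
$d$ preserves each $b^iO$ and is the identity outside their union, so $dT=T$. Both
sides of the second equation in \eqref{eq:measures} equal $b^nE$.
\end{proof}

For $Y,Y'\subseteq A$, write $Y\sim Y'$ if there are $\gamma\in G$ and a clock
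$(c,O,L,E)$ that measures both $\tau$ and $\gamma\tau$, with
\[
 L\subseteq Y\cap\gamma Y',\qquad\Stop(c,L,E)\neq\varnothing .
\]
Call $N\subseteq A$ a \emph{number} if it is minimal among the nonempty sets
$Y\subseteq A$ with $Y\not\sim A-Y$. This is a first-order condition with
parameters $\tau$.

\begin{lem}\label{lem:numbers}
If $\tau$ is a ruler, then its numbers are exactly the sets $N_n$.
\end{lem}
\begin{proof}
We claim that $Y\sim Y'$ if and only if $Y$ and $Y'$ meet a common $N_n$. If
$Y\sim Y'$, then some arrival set $L_n$ of the witnessing clock is nonempty. By
Lemma~\ref{lem:measure}(1), it lies in $Y\cap N_n$ and in $\gamma(Y'\cap N_n)$.

Conversely, suppose that both sets meet $N_n$. By topological transitivity there is
a $\gamma$ for which
\[
 O=Y\cap N_n\cap\gamma(Y'\cap N_n)
\]
is nonempty. By Lemma~\ref{lem:measure}(2), a standard clock of length $n$ in $O$
measures both $\tau$ and $\gamma\tau$. This proves the claim.

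Since $A=\bigoplus_nN_n$, it follows that $Y\not\sim A-Y$ exactly when $Y$ is a
join of some of the sets $N_n$.
\end{proof}

\subsection{Powers}
Let $g\in G$, let $N$ be a number, and let $U\in\ro(X)$. Define $\Pow(g,N,U)$ to be
the join of all the sets $\Stop(gd,L,F)$, where
\begin{enumerate}
\item $\kappa=(c,O,L,E)$ is a clock with $O\subseteq U$;
\item for some $\gamma\in G$, we have $L\subseteq\gamma N$ and $\kappa$ measures
$\gamma\tau$;
\item $(d,F,S)$ is an extension of $\kappa$ along $g$.
\end{enumerate}

\begin{lem}\label{lem:power}
If $\tau$ is a ruler and $g$ is aperiodic, then $\Pow(g,N_n,U)=g^nU$.
\end{lem}
\begin{proof}
For a clock as above we have $L\subseteq\gamma N_n$ and $L_k\subseteq\gamma N_k$
for all $k$. Hence $L_k$ is empty for $k\neq n$. By Lemma~\ref{lem:sound},
\[
 \Stop(gd,L,F)=g^nc^nL_n\subseteq g^nO\subseteq g^nU .
\]

Conversely, let $U'\subseteq U$ be nonempty. Choose $\gamma$ so that $U'$ meets
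$\gamma N_n$, and choose a nonempty $O\subseteq U'\cap\gamma N_n$ with
$O,gO,\ldots,g^nO$ pairwise disjoint. A standard clock of length $n$ in $O$
measures $\gamma\tau$. By Lemma~\ref{lem:complete}, it contributes the nonempty set
$g^nE\subseteq g^nU'$ to the join. The join is therefore dense in $g^nU$, and both
sets are regular open.
\end{proof}

For aperiodic $g$, the element $g^n$ is thus definable from $g$, $N_n$ and $\tau$:
it is the unique $h$ with $hU=\Pow(g,N_n,U)$ for all $U$. Fix an aperiodic $f$. It
has infinite order, and its positive powers are aperiodic. Hence
\begin{equation}\label{eq:operations}
\begin{aligned}
 m+n=k&\ \Longleftrightarrow\ f^mf^n=f^k,\\
 mn=k&\ \Longleftrightarrow\
 \bigl[f^m=1\wedge f^k=1\bigr]\vee\bigl[f^m\neq1\wedge(f^m)^n=f^k\bigr].
\end{aligned}
\end{equation}
These formulae define addition and multiplication on the numbers.

\subsection{Naming a $\pi$-base}
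A disjoint family of sets cannot be a $\pi$-base. We show that its translates under
one aperiodic element can be. The idea resembles the construction of generators
modulo meager sets; compare \cite{Tserunyan}.

\begin{lem}\label{lem:markers}
Let $f$ be aperiodic, and let $V_0,V_1,\ldots$ be nonempty. There are pairwise
disjoint nonempty sets $M_j$ and integers $k_j\geq0$ such that
$f^{k_j}M_j\subseteq V_j$.
\end{lem}
\begin{proof}
Put $u=f^{-1}$. Call a set $R$ \emph{large} if, for every nonempty $V$, there are
infinitely many $k\geq0$ with $u^kV\cap R\neq\varnothing$. The whole space is
large.

Let $R$ be large and let $V$ be nonempty. Choose $k\geq0$ so that
$W=u^kV\cap R$ is nonempty, and then choose $l\geq1$ so that $u^lW$ meets $R$. By
aperiodicity, there is a nonempty $M\subseteq W\cap u^{-l}R$ with
$u^lM\cap M=\varnothing$. Then $f^kM\subseteq V$ and $u^lM\subseteq R-M$.

The set $R-M$ is again large. Indeed, if $u^iV'$ meets $R$, then it meets $R-M$ or
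it meets $M$. In the second case, $u^{i+l}V'$ meets $R-M$.

Starting with $R_0=X$, apply this construction to $R_j$ and $V_j$ to obtain
$M_j\subseteq R_j$, and put $R_{j+1}=R_j-M_j$.
\end{proof}

\begin{defn}\label{def:frame}
A \emph{frame} is a tuple $p=(f,b,A,T)$ with the following properties, where
numbers and powers are defined by the formulae above with $\tau=(b,A,T)$.
\begin{enumerate}
\item The numbers are pairwise disjoint.
\item The formulae \eqref{eq:operations} define operations on the numbers that
satisfy the axioms of Robinson arithmetic.
\item For every $Y$, induction holds for the set of numbers contained in $Y$.
\item The sets $\Pow(f,K,N)$, where $K$ and $N$ range over numbers, form a
$\pi$-base.
\end{enumerate}
\end{defn}

Being a frame is a first-order condition.

\begin{prop}\label{prop:frames}
Frames exist. Every frame defines a copy of standard second-order arithmetic,
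together with an enumeration $i\mapsto B_i$ of a $\pi$-base by its numbers.
\end{prop}
\begin{proof}
Choose an aperiodic $f$ by Lemma~\ref{lem:generic}. Apply Lemma~\ref{lem:markers}
to a countable $\pi$-base $(V_j)$, and apply Lemma~\ref{lem:product} to the
resulting sets $M_j$ to obtain $b$. Choose a nonempty $N_j\subseteq M_j$ such that
$N_j,bN_j,\ldots,b^jN_j$ are pairwise disjoint, and put
\[
 A=\bigoplus_jN_j,\qquad T=\bigoplus_jb^jN_j .
\]
The sets $M_j$ are disjoint and $b$-invariant, so $(b,A,T)$ is a ruler with arrival
sets $N_j$. Moreover, $f^{k_j}N_j\subseteq V_j$. By Lemmas~\ref{lem:numbers}
and~\ref{lem:power}, the tuple $(f,b,A,T)$ is a frame.

Now let $p$ be any frame. Since the numbers are disjoint and nonempty, every set of
numbers is the set of those contained in some $Y$, namely in its join. Condition
(3) is therefore the full induction axiom. By Dedekind's theorem the numbers form a
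standard copy of $\N$, and the sets $Y$ represent all of its subsets. The
enumeration $(B_i)$ is obtained from condition (4) and a pairing function.
\end{proof}

\section{Finite axiomatizability among Polish groups}\label{sec:fa}

\subsection{Recognizing the class $\RR$}
We first observe that a group $G\in\RR$ can be definably injected into any local
part of its Boolean algebra. Let $p$ be a frame, and let $U\in\ro(X)$ be nonempty.
Since $X$ has no isolated points, there is a function $e\colon\N^2\to\N$ such that
the sets $B_{e(i,j)}$ are pairwise disjoint and contained in $U$. The function $e$
is represented by one parameter $Y$. With $D$ as in \eqref{eq:diagram}, the map
\begin{equation}\label{eq:injection}
 g\longmapsto\bigoplus_{(i,j)\in D(g)}B_{e(i,j)}
\end{equation}
is injective by Lemma~\ref{lem:continuity}. Its graph is defined by a fixed formula
$\iota$, with parameters $p$ and $Y$.

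The formulae that we have constructed make sense in any group. When $\preceq$ is a
preorder, let $\BB$ be the quotient poset, and let $[h]\in\BB$ be the class of $h$.
The group acts on $\BB$ by conjugation. Let $\Theta$ be the conjunction of the
following statements.
\begin{enumerate}
\item[(A1)] The relation $\preceq$ is a preorder, and $\BB$ is a nontrivial Boolean
algebra with least element $[1]$.
\item[(A2)] The action on $\BB$ is faithful, and each $h$ fixes every element
disjoint from $[h]$. Any two nonzero elements have translates that are not
disjoint.
\item[(A3)] For some $(f,b,A,T)$, the numbers are nonzero and pairwise disjoint,
the element $\Pow(f,K,N)$ exists and is nonzero for all numbers $K,N$, and every
nonzero element of $\BB$ lies above one of this form.
\item[(A4)] For every nonzero $U\in\BB$, there are parameters with which $\iota$
defines an injection from the group into $\{W\in\BB:W\leq U\}$.
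\end{enumerate}

\begin{prop}\label{prop:recognition}
An uncountable Polish group satisfies $\Theta$ if and only if it belongs to $\RR$.
\end{prop}
\begin{proof}
Groups in $\RR$ satisfy $\Theta$, by Lemma~\ref{lem:generic},
Proposition~\ref{prop:frames} and \eqref{eq:injection}.

Conversely, let $H$ be an uncountable Polish group satisfying $\Theta$, and let $X$
be the Stone space of $\BB$. By (A1) and (A2), the group $H$ acts faithfully and
topologically transitively on $X$, and each $h$ is the identity outside the clopen
set $[h]$. Thus, if $U\in\BB$ is nonzero, every $W\leq U$ has the form $[h]$ with
$h\in H[U]$. By (A4) there are uncountably many such $W$. The action is therefore
locally uncountable.

Lemma~\ref{lem:ccc} now shows that there are only countably many numbers in (A3).
Hence $X$ has a countable $\pi$-base, and $H\in\RR$.
\end{proof}

We did not need to show directly that the arithmetic interpreted in $H$ is
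standard. Once $H$ is known to lie in $\RR$, this follows from
Proposition~\ref{prop:frames}, and so ultimately from the completeness of $H$.

\subsection{Expressing isomorphism}
Given a code $c$, elements of $G_c$ are represented by rapidly converging Cauchy
sequences, and closed subsets are represented by the basic balls that they miss.
Equality, multiplication and membership in a closed set are all expressible in
second-order arithmetic.

Let $G\in\RR$, and let $p$ be a frame. Let $c$ and $z$ be reals of the copy of
second-order arithmetic defined by $p$, where $c$ is a code and $z$ represents a
double sequence of closed sets $F_{ij}\subseteq G_c$. Consider the relation between
$x\in G_c$ and $g\in G$ given by
\begin{equation}\label{eq:iso}
 \forall i\,\forall j\quad
 \bigl[x\in F_{ij}\ \longleftrightarrow\ gB_i\subseteq B_j\bigr].
\end{equation}
It is defined in $G$ by a fixed formula with parameters $p,c,z$. Hence there is a
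group formula $\mathrm{Iso}(p,c,z)$ asserting that \eqref{eq:iso} is the graph of a
group isomorphism $G_c\to G$.

\begin{lem}\label{lem:iso}
For every frame $p$ and every code $c$, the groups $G_c$ and $G$ are topologically
isomorphic if and only if $G\models\exists z\,\mathrm{Iso}(p,c,z)$.
\end{lem}
\begin{proof}
Let $\varphi\colon G_c\to G$ be a topological isomorphism, and put
\[
 F_{ij}=\{x\in G_c:\varphi(x)B_i\subseteq B_j\}.
\]
These sets are closed by Lemma~\ref{lem:closed}. Since $D$ is injective,
\eqref{eq:iso} is the graph of $\varphi$. Conversely, if $\mathrm{Iso}(p,c,z)$
holds, then $G_c$ and $G$ are abstractly isomorphic. The isomorphism is a
homeomorphism by Lemma~\ref{lem:continuity}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:biint}]
A frame $p$ interprets second-order arithmetic in $G$, and a code $c$ for $G$
interprets $G$ in second-order arithmetic. By Lemma~\ref{lem:iso}, the isomorphism
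between $G$ and its copy under the composite interpretation is definable in $G$.

For the other composite, take as a parameter a real listing elements $x_n\in G_c$
whose extended supports are the successive numbers of $p$. The maps $n\mapsto[x_n]$
and $R\mapsto\bigoplus_{n\in R}[x_n]$ are definable in second-order arithmetic, and
they form the required isomorphism.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\psi$ define $\CC$. Let $\Theta_\CC$ be the conjunction of $\Theta$ with the
following statement: there is a frame $p$, and there are reals $c,z$ in its copy of
second-order arithmetic, such that $c$ is a code and both $\psi(c)$ and
$\mathrm{Iso}(p,c,z)$ hold.

Let $H$ be an uncountable Polish group. By Proposition~\ref{prop:recognition}, it
satisfies $\Theta$ exactly when $H\in\RR$. In that case frames exist, and every
frame evaluates $\psi$ correctly, by Proposition~\ref{prop:frames}. By
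Lemma~\ref{lem:iso}, the second conjunct then holds exactly when $H\in\CC$.
\end{proof}

\section{Action rigidity and geometric structures}\label{sec:geometry}

Compact metric spaces, continuous and smooth maps, and tensor fields are all coded
by reals. So is a continuous homomorphism of Polish groups, since it is determined
on a countable dense set. Statements that quantify only over such objects are thus
expressible in second-order arithmetic, and we use this without further comment.

\subsection{Definable isomorphism types}
By Theorem~\ref{thm:main}, a group in $\RR$ is finitely axiomatizable among Polish
groups as soon as its isomorphism class is definable. For smooth structures, this
will follow from their stability under perturbation.

Let $M\subseteq\R^d$ be a closed connected smooth manifold. Suppose that it carries
a volume form, a contact structure, a symplectic form, or no additional structure.
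Choose a connected compact rational polyhedron $P$ that contains $M$ in its
interior and lies in a tubular neighborhood of $M$. Let $r\colon P\to M$ be the
tubular projection. The structure on $M$ is the restriction of a smooth tensor
field $\alpha$ on $P$, where a hyperplane field is recorded by its orthogonal
projections.

A \emph{presentation} is a pair $(r',\alpha')$ in which $r'$ is a smooth retraction
of $P$ onto a closed submanifold $M'\subseteq\Int P$, and $\alpha'$ is a smooth
tensor field restricting to a structure of the same kind on $M'$. If
$(r',\alpha')$ is $C^\infty$-close to $(r,\alpha)$, then $r'|_M$ embeds $M$ in the
connected manifold $M'$, which has the same dimension. It is therefore a
diffeomorphism, and it pulls the structure on $M'$ back to one close to the
original.

The pair $(r,\alpha)$ has arbitrarily small neighborhoods described by finitely
many rational polynomials and rational bounds. Consequently:
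\begin{itemize}
\item[$(*)$] for arbitrarily small neighborhoods of $(r,\alpha)$, the automorphism
groups of the presentations in that neighborhood form a definable class.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{thm:fa}]
Each group in the statement is Polish, and its natural action shows that it belongs
to $\RR$. For the closure of the Grigorchuk group, note that the rigid stabilizers
of cylinders are infinite compact groups, and so are uncountable. It remains to
show that each isomorphism class is definable.

For (1), by \cite{KKN} there is a group sentence $\phi_M$ such that a compact
connected manifold $N$ is homeomorphic to $M$ exactly when
$\Homeo(N)\models\phi_M$. This condition on a code for $N$ is a formula of
second-order arithmetic. Hence the homeomorphism type of $M$ is definable, and so
is the isomorphism class of $\Homeo(M)$.

For (2) and (3), we apply $(*)$. All nearby presentations give diffeomorphic
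manifolds. Nearby volume forms are equivalent up to a constant factor \cite{Moser},
and nearby contact structures are isotopic \cite{Gray}. All groups in the resulting
class are therefore isomorphic.

For (4), rescale $\omega$ so that its class is rational. Fix finitely many rational
polyhedral cycles in $P$ whose images under $r$ form a basis of $H_2(M;\Q)$. In
$(*)$, require in addition that $(r')^*\alpha'$ have the same integrals over these
cycles as $r^*\omega$. These integrals are rational numbers, so the class remains
definable. The forms obtained on $M$ are close to $\omega$ and cohomologous to it,
and hence are isotopic to $\omega$ \cite{Moser}.

The groups in (5) are specified without parameters by their definitions.
\end{proof}

\subsection{Action rigidity}

\begin{proof}[Proof of Theorem~\ref{thm:action}]
Let $\CC$ be the class of Polish groups with a faithful, locally dense, locally
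uncountable action on $M$.

A locally dense action of a group $H$ on $M$ is minimal. Indeed, if
$y\in\cl(Hx)$, then $\cl(Hy)$ is a neighborhood of $y$. It therefore meets $Hx$, so
$\cl(Hx)=\cl(Hy)$. The orbit closures thus partition the connected space $M$ into
open sets. In particular, $\CC\subseteq\RR$.

By Lemma~\ref{lem:continuity}, each of these actions is given by a continuous
homomorphism into $\Homeo(M)$, and so it is coded by a real. We saw above that the
homeomorphism type of $M$ is definable. Hence $\CC$ is a definable class, and we
may take $\Theta_M=\Theta_\CC$.
\end{proof}

\subsection{Contact and symplectic manifolds}
The following reconstruction statement is known; see \cite{Banyaga}. We include the
short argument, which goes back to Takens \cite{Takens}.

\begin{lem}\label{lem:takens}
Connected contact manifolds with isomorphic contactomorphism groups are
contactomorphic. Connected symplectic manifolds with isomorphic symplectomorphism
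groups are symplectomorphic up to scale.
\end{lem}
\begin{proof}
The actions are locally dense, so by Rubin's theorem the isomorphism is conjugation
by a homeomorphism $\varphi\colon M\to N$. Let $x\in M$. Choose flows
$\theta_1,\ldots,\theta_n$ preserving the structure, whose generators form a basis
of $T_xM$. Each $\varphi\theta_i\varphi^{-1}$ is a continuous flow by smooth
diffeomorphisms, and so is a smooth flow \cite{BM}. It follows that $\varphi$ is
smooth in the local coordinates
$(t_1,\ldots,t_n)\mapsto\theta_1^{t_1}\cdots\theta_n^{t_n}(x)$. By symmetry,
$\varphi$ is a diffeomorphism.

The structure pulled back from $N$ is invariant under the automorphism group of
$M$. In the symplectic case, the stabilizer of $x$ acts on $T_xM$ through the full
symplectic group, whose only invariant two-forms are the multiples of $\omega_x$.
The factor is constant by transitivity. In the contact case, the stabilizer acts
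irreducibly on $\xi_x$ when $\dim M\geq3$, so $\xi_x$ is the only invariant
hyperplane. In dimension one there is nothing further to prove.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:geometry}]
The groups $\Cont(N,\eta)$ and $\Symp(N,\eta)$ are uncountable and Polish in the
compact-open $C^\infty$ topology, whether or not $N$ is compact. Part (1) and the
last assertion of part (2) thus follow from Theorem~\ref{thm:fa} and
Lemma~\ref{lem:takens}.

For general $\omega$, apply Theorem~\ref{thm:main} to the class in $(*)$. It shows
that $\Symp(N,\eta)\cong\Symp(M,\omega')$ for some $\omega'$ in the prescribed
neighborhood of $\omega$. Now apply Lemma~\ref{lem:takens}.
\end{proof}

\subsection{Independence}

\begin{proof}[Proof of Theorem~\ref{thm:independence}]
(1) Under $V=L$, the reals have a well-ordering that is definable without
parameters in second-order arithmetic \cite[Chapter~25]{Jech}. For $n\in\N$, let
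$\CC_n$ be the class of Polish groups whose least code contains $n$. Here the least
code is taken over the whole topological isomorphism class. Each $\CC_n$ is
definable.

Let $G\in\RR$, and let $H\equiv G$ be an uncountable Polish group. By
Proposition~\ref{prop:recognition} we have $H\in\RR$. By Theorem~\ref{thm:main},
the groups $G$ and $H$ belong to the same classes $\CC_n$. They therefore have the
same least code, and are isomorphic. The statement about symplectic manifolds
follows from Lemma~\ref{lem:takens}.

(2) Let $\Omega=\SL_4(\R)/\Sp_4(\R)$ be the space of linear symplectic forms on
$T^4$ with Pfaffian one. For a group sentence $\phi$, the set
\[
 \Omega_\phi=\{\omega\in\Omega:\Symp(T^4,\omega)\models\phi\}
\]
is projective and invariant under $\SL_4(\Z)$. Since $\Sp_4(\R)$ is closed and
noncompact, Moore's theorem \cite{Moore} shows that $\SL_4(\Z)$ acts ergodically on
$\Omega$. In particular, the action is topologically transitive.

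By hypothesis, $\Omega_\phi$ has the Baire property. It is therefore meager or
comeager, by the topological zero--one law \cite[Theorem~8.46]{Kechris}. There are
countably many sentences, so the theory of $\Symp(T^4,\omega)$ is constant on a
comeager subset of $\Omega$.

On the other hand, suppose that $\omega,\eta\in\Omega$ are symplectomorphic up to
scale. Passing to cohomology gives $\eta=\lambda\gamma^*\omega$ with
$\gamma\in\GL_4(\Z)$, and comparing Pfaffians gives $\lambda=\pm1$. Each
equivalence class in $\Omega$ is thus countable. A comeager subset of $\Omega$ is
uncountable, so it contains two inequivalent forms.
\end{proof}

\end{document}
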